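\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{conj}[thm]{Conjecture}

\newcommand{\ii}{\sqrt{-1}}
\newcommand{\db}{\bar\partial}
\newcommand{\ddb}{\sqrt{-1}\partial\bar\partial}
\newcommand{\nb}{\overline{\nabla}}
\newcommand{\cD}{\mathcal D}
\newcommand{\bD}{\mathbb D}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ind}{\operatorname{ind}}

\begin{document}

\title{A Nakai--Moishezon criterion on pluriclosed manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the Nakai--Moishezon criterion for nef line bundles on compact pluriclosed manifolds of any dimension, and more generally on manifolds with a plurinegative Hermitian metric. Neither a K\"ahler metric nor a bound on Monge--Amp\`ere masses is assumed, and projectivity is part of the conclusion. On the same manifolds we prove the Demailly--P\u{a}un conjecture for nef line bundles that have no null subvariety. The proof replaces mass concentration by the index theorem for a Dirac operator whose Bochner formula has no first-order torsion term.
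\end{abstract}

\tableofcontents

\section{Introduction}

The Nakai--Moishezon criterion detects ampleness by intersection numbers. Together with Yau's theorem \cite{Yau}, it decides when the complex Monge--Amp\`ere equation is solvable in the class of a line bundle on a projective manifold. Demailly and P\u{a}un extended it to compact K\"ahler manifolds \cite{DP}. Their method led to numerical criteria for the J-equation \cite{Chen} and for generalized Monge--Amp\`ere equations \cite{DatarPingali}. Chen, Nie and Xu treated complex Hessian type equations on projective manifolds \cite{CNX}, and Fu, Li, Zhang and Zhang then replaced projectivity by the K\"ahler condition \cite{FLZZ}; see also \cite{FangMa}. In all of these works a K\"ahler form keeps the masses of approximate solutions bounded.

Demailly and P\u{a}un conjectured that the key step of their proof holds on every compact complex manifold. This is known when there is a Hermitian form $\chi$ with $\partial\db\chi=\partial\db\chi^2=0$ \cite{Chiose}, and more generally under the bounded mass property \cite{GL}; see also \cite{BGL} and, for line bundles, \cite[Section~5]{LMMW}. It is also known for smooth semipositive line bundles \cite{Siu84,Dem85} and for smooth semipositive classes on pluriclosed manifolds \cite{Nguyen}. However, Xia and Zhang showed that the bounded mass property fails on the Hopf threefold \cite{XZ}. We give an argument that does not use Monge--Amp\`ere masses.

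Throughout, $M$ is a compact connected complex manifold of dimension $n$, and $\chi$ is a Hermitian form on $M$.

\begin{defn}
The form $\chi$ is \emph{pluriclosed} if $\partial\db\chi=0$. We call it \emph{plurinegative} if at each point
\begin{equation}\label{negative}
 -\ddb\chi=\sum_a\eta_a\wedge\bar\eta_a
\end{equation}
for some $(2,0)$-forms $\eta_a$, which may be zero.
\end{defn}

Condition \eqref{negative} lies between strong and weak negativity of $\ddb\chi$; see \cite{AGL} for a study of such sign conditions. Pluriclosed metrics exist on all compact surfaces and on all generalized K\"ahler manifolds. The standard metric $\chi=|z|^{-2}\ddb|z|^2$ on a Hopf manifold is plurinegative, because $\ddb\chi=-(\ddb\log|z|^2)^2$. The existence of a plurinegative metric passes to products, submanifolds and blowups.

Let $L$ be a holomorphic line bundle with a smooth metric $h_0$ and curvature form $\omega_0$. We write $[\omega_0]=2\pi c_1(L)$ for the Bott--Chern class. Recall that $L$ is \emph{nef} if for every $\epsilon>0$ this class contains a smooth form that is at least $-\epsilon\chi$. Our first result is the numerical criterion.

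\begin{thm}\label{Main1}
Suppose that $\chi$ is plurinegative and $L$ is nef. Let $c_0$ be a smooth positive function with $\int_M\omega_0^n=\int_Mc_0\chi^n$. The following are equivalent:
\begin{enumerate}
\item The equation $\omega^n=c_0\chi^n$ has a unique K\"ahler solution $\omega\in[\omega_0]$.
\item $M$ is projective and $L$ is ample.
\item For every irreducible subvariety $V\subset M$ of dimension $0<p<n$,
\[
 \int_V\omega_0^p>0.
\]
\end{enumerate}
\end{thm}

Nefness plays the role of the condition along a path, which is needed already on non-projective K\"ahler manifolds \cite{DP}.

The criterion follows from a formula for the volume
\[
 \vol(L)=\limsup_{k\to\infty}\frac{n!}{k^n}\,h^0(M,L^k).
\]
We say that $L$ is \emph{big near} a closed set $Z$ if there are a quasi-plurisubharmonic function $u$ on $M$ and a constant $\delta>0$ such that $\omega_0+\ddb u\ge\delta\chi$, as currents, on some neighborhood of $Z$. This holds trivially if $Z$ is empty or finite. For a closed positive current $T$, let $E_c(T)$ be the set where its Lelong number is at least $c$.

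\begin{thm}\label{Main2}
Suppose that $\chi$ is plurinegative and $L$ is nef. Assume that there is a closed positive current $T\in[\omega_0]$ such that $L$ is big near $E_c(T)$ for every $c>0$. Then
\[
 \vol(L)=c_1(L)^n.
\]
In particular $c_1(L)^n\ge0$. If $c_1(L)^n>0$, then $L$ is big and $M$ is Moishezon.
\end{thm}

No uniformity in $c$ is required. The hypothesis on $T$ follows from a numerical one.

\begin{cor}\label{Cor}
Suppose that $\chi$ is plurinegative and $L$ is nef. If $\int_V\omega_0^p\ne0$ for every irreducible subvariety $V$ of dimension $0<p<n$, then $\vol(L)=c_1(L)^n$.
\end{cor}

These results should be measured against the following conjecture.

\begin{conj}\label{Conj}
Let $\alpha$ be a nef Bott--Chern $(1,1)$-class on a compact complex manifold of dimension $n$.
\begin{enumerate}
\item (\cite[Conjecture~0.8]{DP}) If $\alpha^n>0$, then $\alpha$ contains a K\"ahler current.
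\item (See \cite[Section~5]{Tosatti}) One has $\alpha^n\ge0$.
\end{enumerate}
\end{conj}

Corollary~\ref{Cor} proves both parts, in every dimension, in the case that the Nakai--Moishezon criterion needs. We do not prove the full conjecture. Our argument needs a line bundle and a plurinegative metric. When $L$ has a null subvariety, that is, one with $\int_V\omega_0^p=0$, it also needs the local hypothesis of Theorem~\ref{Main2}.

Popovici \cite{Popovici} expresses $\vol(L)$ through the absolutely continuous parts of positive currents rather than through intersection numbers. In the special case where all Lelong numbers of $T$ vanish, the regularization stated in \cite[Theorem~1.2]{Popovici}, combined with \cite{Dem85}, would give another route to Theorem~\ref{Main2} that does not use $\chi$. Our proof is independent of that result.

The analytic core of the paper is an inequality for a single line bundle. Put
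\[
 \ind(L)=\sum_{q=0}^n(-1)^qh^q(M,K_M\otimes L).
\]

\begin{thm}\label{Main3}
Under the hypotheses of Theorem~\ref{Main2},
\[
 -\sum_{q\ \mathrm{odd}}h^0(M,\Omega^{n-q}\otimes L)\ \le\ \ind(L)\ \le\ \sum_{q\ \mathrm{even}}h^0(M,\Omega^{n-q}\otimes L).
\]
\end{thm}

If $M$ is K\"ahler and $T$ has trivial multiplier ideal, this follows from the hard Lefschetz theorem of Demailly, Peternell and Schneider \cite{DPS}. On a Hermitian manifold, torsion terms spoil the Bochner--Kodaira formula on which their proof rests. An index, however, does not depend on terms of order zero. We may therefore modify the Dirac operator until the only remaining torsion term is $\ddb\chi$.

The special role of $\partial\db\chi=0$ for Dirac operators goes back to Bismut \cite{Bismut}. Our identity is obtained by Siu's $\partial\db$-Bochner method \cite{Siu82}, applied to the Mukai pairing. For a trivial bundle and a pluriclosed metric it is a form of Cavalcanti's Hodge identities \cite{Cavalcanti}. The second ingredient is a family of smooth metrics on $L$ for which solutions of the Dirac equation cannot concentrate on the singular set of $T$.

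We collect known results in Section~2 and prove the Bochner identity in Section~3. In Section~4 we derive Theorem~\ref{Main1} and Corollary~\ref{Cor} from Theorem~\ref{Main2}, which is reduced to Theorem~\ref{Main3} in Section~5. The remaining sections prove Theorem~\ref{Main3}: we construct the metrics in Section~6, prove weighted estimates in Section~7, and conclude in Section~8.

\section{Preliminaries}

Functions are integrated against $dV=\chi^n/n!$. We abbreviate quasi-plurisubharmonic to quasi-psh, and such functions are never identically $-\infty$. Lelong numbers are normalized by $\nu(\log|z|^2,0)=1$. Every nef class contains a closed positive current, by the $L^1$ compactness of normalized quasi-psh functions.

\begin{thm}[Siu \cite{Siu74}, Skoda \cite{Skoda}]\label{SiuSkoda}
Let $u$ be quasi-psh on $M$. Its Lelong numbers are bounded, and $\{\nu(u,\cdot)\ge c\}$ is a proper analytic subset for each $c>0$. If $\nu(u,x)<1$, then $e^{-u}$ is integrable near $x$.
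\end{thm}

The next statement is \cite[Main Theorem~1.1]{Dem92}, with the cutoff level taken larger than all Lelong numbers. It holds for any Hermitian form $\chi$.

\begin{thm}[Demailly]\label{Reg}
Let $u$ be quasi-psh with $\omega_0+\ddb u\ge\beta$, where $\beta$ is a continuous real $(1,1)$-form. There are smooth functions $u_j$ decreasing to $u$, and a decreasing sequence of continuous functions $\lambda_j\ge0$, such that
\[
 \omega_0+\ddb u_j\ge\beta-\lambda_j\chi
\]
and $\lambda_j(x)\to0$ at every point with $\nu(u,x)=0$.
\end{thm}

We use two consequences of Dini's theorem. If $u\le-1$, then $u_j\le0$ for large $j$. If $u$ is bounded, then $\lambda_j\to0$ uniformly.

\begin{thm}[H\"ormander \cite{Hormander}]\label{Hor}
Let $B\subset\mathbb C^n$ be a ball of radius $r$, let $\psi$ be plurisubharmonic on $B$, and let $\xi$ be a $\db$-closed $(0,1)$-form in $L^2(e^{-\psi})$. There is a function $v$ with $\db v=\xi$ and
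\[
 \int_B|v|^2e^{-\psi}\le Cr^2\int_B|\xi|^2e^{-\psi},
\]
where $C$ is an absolute constant.
\end{thm}

A reduced compact complex space is \emph{Moishezon} if each of its irreducible components is bimeromorphic to a projective variety.

\begin{thm}\label{Moi}
\begin{enumerate}
\item A compact connected complex manifold carrying a line bundle of positive volume is Moishezon. A surjective holomorphic image of a Moishezon manifold is Moishezon.
\item If $M$ is Moishezon and $L$ is nef, then $\vol(L)=c_1(L)^n$.
\item A line bundle on a Moishezon space is ample if its top self-intersection is positive on every irreducible subvariety of positive dimension.
\end{enumerate}
\end{thm}

For (1), see \cite[Section~2.2]{MM} and \cite[Section~3]{Ueno}. For (2), pull back to a projective modification and apply \cite[Corollary~1.4.41]{Laz}. Statement (3) is Moishezon's theorem. It is also \cite[Theorem~3.11]{Kollar}, since Moishezon spaces are algebraic spaces \cite{Artin}.

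The next two lemmas are standard; compare \cite[Section~3]{DP}.

\begin{lem}\label{Extend}
Let $Z\subset M$ be an analytic subset on which $L$ is ample. There is $v\in C^\infty(M)$ such that $\omega_0+\ddb v>0$ near $Z$.
\end{lem}

\begin{proof}
Choose sections $\sigma_a$ of $L^k|_Z$ that embed $Z$ in a projective space. Cover $Z$ by finitely many open sets $U_j\subset M$ on which the $\sigma_a$ have holomorphic extensions $\sigma_{a,j}$ and the ideal of $Z$ has generators $g_{j,l}$. Choose $0\le\theta_j\in C_c^\infty(U_j)$ with $\sum\theta_j=1$ near $Z$. On a neighborhood of $Z$, set
\[
 v_0=\frac1k\log\sum_a\Big|\sum_j\theta_j\sigma_{a,j}\Big|^2_{h_0^k},\qquad w=\sum_{j,l}\theta_j|g_{j,l}|^2.
\]
Near $x\in Z\cap U_j$, the function $v_0$ differs from $\frac1k\log\sum_a|\sigma_{a,j}|^2_{h_0^k}$ by $\operatorname{Re}\sum_lb_lg_{j,l}$, with $b_l$ smooth. The complex Hessian of this difference vanishes on the Zariski tangent space $T_xZ$. Hence $\omega_0+\ddb v_0$ is positive definite on $T_xZ$. The form $\ddb w$ is semipositive at $x$, with kernel $T_xZ$. Since the unit sphere bundle of $TM|_Z$ is compact, $\omega_0+\ddb(v_0+Cw)$ is positive at every point of $Z$ when $C$ is large. Multiply $v_0+Cw$ by a cutoff function equal to $1$ near $Z$.
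\end{proof}

\begin{lem}\label{Resolve}
Suppose that $\chi$ is plurinegative, and let $V\subset M$ be an irreducible subvariety. There are a modification $\mu:Y\to V$ with $Y$ smooth, a plurinegative Hermitian form $\chi_Y$, and a quasi-psh function $\rho$ on $Y$, such that $\mu^*\chi+\ddb\rho\ge\chi_Y$.
\end{lem}

\begin{proof}
First let $\pi$ be the blowup of a submanifold, with exceptional divisor $E=\{s_E=0\}$. Choose a metric on $\mathcal O(E)$ whose curvature $\theta_E$ is negative on the fibers of $\pi$. For small $\epsilon>0$, the form $\chi_1=\pi^*\chi-\epsilon\theta_E$ is positive, and
\[
 \pi^*\chi+\ddb(\epsilon\log|s_E|^2)\ge\chi_1.
\]
It is plurinegative because $\theta_E$ is closed and \eqref{negative} is preserved by holomorphic pullback.

Now take an embedded resolution of $V$ by finitely many blowups with smooth centers \cite{Wlo}, and apply this construction at each step. Restrict the final form, and the sum of the pulled-back potentials, to the strict transform $Y$. The potential restricts to a quasi-psh function because $Y$ is not contained in the exceptional locus.
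\end{proof}

\section{The Bochner identity}

In this section $h$ is any smooth metric on $L$. Let $D=D'+\db$ be its Chern connection and $\omega$ its curvature form, so that $D^2=-\ii\,\omega$. Locally write $\chi=\ii\sum_je^j\wedge\bar e^j$. The forms $e^I\wedge\bar e^J$ are orthonormal, and $\iota_j$ denotes the adjoint of $e^j\wedge$. Put
\[
 S=\bigoplus_{p=0}^n\Lambda^{p,0}\otimes L=S^+\oplus S^-,
\]
where $S^+$ consists of the terms with $n-p$ even and $S^-$ of those with $n-p$ odd. We write sections of $S$ as $\gamma=\sum\gamma_p$, with $\gamma_p=0$ for $p<0$. For $\xi=\sum_j\bar e^j\wedge\xi_j$ with $\xi_j\in S$, the element $\tr\xi=\sum_j\iota_j\xi_j$ of $S$ is independent of the unitary coframe.

\begin{defn}
For a smooth section $\gamma$ of $S$, set
\[
 \nb\gamma=\db\gamma-\ii\,\partial\chi\wedge\gamma,\qquad \cD\gamma=D'\gamma-\tr\nb\gamma.
\]
\end{defn}

The operator $\nb$ does not depend on $h$. It is triangular with respect to the degree, since the $(p,1)$-component of $\nb\gamma$ is $\db\gamma_p-\ii\,\partial\chi\wedge\gamma_{p-2}$. Thus
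\begin{equation}\label{triangular}
 |\db\gamma_p|\le|\nb\gamma|+C|\gamma_{p-2}|
\end{equation}
pointwise, where $C$ depends only on $\chi$. The operator $\cD$ interchanges $S^+$ and $S^-$. We write $\cD^\pm$ for its restriction to sections of $S^\pm$.

\begin{lem}\label{Index}
The operators $\cD^\pm$ are elliptic, and $\dim\ker\cD^\pm\ge\pm\ind(L)$.
\end{lem}

\begin{proof}
The operator $-\tr\db$ has the same principal symbol as $(D')^*$. So $\cD$ differs from the elliptic operator $D'+(D')^*$ by a term of order zero, and the two have the same index on $S^\pm$. In a holomorphic frame, $D'\gamma=h^{-1}\partial(h\gamma)$. Hence the conjugate-linear map $\gamma\mapsto h\bar\gamma$ identifies the complex $(\Lambda^{\bullet,0}\otimes L,D')$ with $(\Lambda^{0,\bullet}\otimes L^{-1},\db)$. By Hodge theory and Serre duality, the index of $\cD^\pm$ is
\[
 \pm\sum_p(-1)^{n-p}h^p(M,L^{-1})=\pm\ind(L).\qedhere
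\]
\end{proof}

\begin{prop}\label{Bochner}
Suppose that $\chi$ is plurinegative. At each point, choose the coframe so that $\omega=\ii\sum_j\mu_je^j\wedge\bar e^j$, and choose $\eta_a$ as in \eqref{negative}. For every smooth section $\gamma$ of $S$,
\begin{equation}\label{identity}
 \int_M|\cD\gamma|_h^2=\int_M\Big(|\nb\gamma|_h^2+\sum_j\mu_j|e^j\wedge\gamma|_h^2+\sum_a|\eta_a\wedge\gamma|_h^2\Big).
\end{equation}
In particular, if $\cD\gamma=0$ and $\omega\ge m\chi$ for a continuous function $m$, then
\begin{equation}\label{inequality}
 \int_M|\nb\gamma|_h^2+\sum_p(n-p)\int_Mm|\gamma_p|_h^2\le0.
\end{equation}
\end{prop}

\begin{proof}
For $L$-valued forms, write $\{\alpha,\beta\}=h\,\alpha\wedge\bar\beta$. Let $\tau$ act on forms of degree $b$ by the sign $(-1)^{b(b-1)/2}$. If $\beta$ has degree $b$, $\theta$ is a $1$-form and $H$ is a $3$-form, then
\begin{equation}\label{signs}
\begin{gathered}
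 \tau D\beta=(-1)^bD\tau\beta,\qquad \tau(\theta\wedge\beta)=(-1)^b\theta\wedge\tau\beta,\\
 \tau(H\wedge\beta)=(-1)^{b+1}H\wedge\tau\beta.
\end{gathered}
\end{equation}
Define a pointwise sesquilinear pairing $B$ by
\[
 B(\alpha,\beta)\,dV=(\ii)^n\big[e^{-\ii\chi}\wedge\{\alpha,\tau\beta\}\big]_{2n},
\]
where the bracket denotes the part of degree $2n$. Put
\[
 \bD=D-\ii\,\partial\chi\wedge{}.
\]

\emph{Step 1: integration by parts.} Let $\alpha$ and $\beta$ have degrees $a$ and $b$, with $a+b$ odd. By \eqref{signs},
\begin{align*}
 d\{\alpha,\tau\beta\}&=\{D\alpha,\tau\beta\}-\{\alpha,\tau D\beta\},\\
 \{\alpha,\tau(-\ii\,\partial\chi\wedge\beta)\}&=\ii\,\db\chi\wedge\{\alpha,\tau\beta\}.
\end{align*}
Since $d\chi=\partial\chi+\db\chi$, these give
\[
 d\big(e^{-\ii\chi}\wedge\{\alpha,\tau\beta\}\big)=e^{-\ii\chi}\wedge\big(\{\bD\alpha,\tau\beta\}-\{\alpha,\tau\bD\beta\}\big).
\]
Stokes' theorem yields $\int_MB(\bD\alpha,\beta)=\int_MB(\alpha,\bD\beta)$. If $a+b$ is even, both sides vanish. Taking $\alpha=\bD\gamma$ and $\beta=\gamma$, we get
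\begin{equation}\label{parts}
 \int_MB(\bD\gamma,\bD\gamma)=\int_MB(\bD^2\gamma,\gamma).
\end{equation}

\emph{Step 2: two pointwise rules.} If $\alpha$ and $\beta$ are $(p,0)$-forms, then
\[
 B(\alpha,\beta)\,dV=(\ii)^{p^2}\{\alpha,\beta\}\wedge\frac{\chi^{n-p}}{(n-p)!}=\langle\alpha,\beta\rangle\,dV.
\]
Forms of types $(p,0)$ and $(p',0)$ with $p\ne p'$ pair to zero. So $B$ agrees with the Hermitian product on $S$. Next, \eqref{signs} shows that for every $1$-form $\theta$ and all $\alpha,\beta$,
\begin{equation}\label{move}
 B(\theta\wedge\alpha,\beta)=-B(\alpha,\bar\theta\wedge\beta).
\end{equation}

\emph{Step 3: the left side of \eqref{parts}.} We have $\bD\gamma=\beta+\xi$, where $\beta=D'\gamma\in S$ and $\xi=\nb\gamma=\sum\bar e^j\wedge\xi_j$. By Step~2,
\[
 B(\beta,\beta)=|\beta|^2,\qquad B(\xi,\beta)=-\langle\tr\xi,\beta\rangle,\qquad B(\beta,\xi)=-\langle\beta,\tr\xi\rangle.
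\]
Applying \eqref{move} twice, and using $\iota_j(e^k\wedge\cdot)=\delta_{jk}-e^k\wedge\iota_j$, we also find
\[
 B(\xi,\xi)=-\sum_{j,k}\langle e^k\wedge\xi_j,e^j\wedge\xi_k\rangle=|\tr\xi|^2-|\xi|^2.
\]
Therefore
\[
 B(\bD\gamma,\bD\gamma)=|\beta-\tr\xi|^2-|\xi|^2=|\cD\gamma|^2-|\nb\gamma|^2.
\]

\emph{Step 4: the right side of \eqref{parts}.} Because $\partial\chi\wedge\partial\chi=0$, the operator $\bD^2$ is exterior multiplication by
\[
 -\ii\,\omega+\ddb\chi=\sum_j\mu_je^j\wedge\bar e^j-\sum_a\eta_a\wedge\bar\eta_a.
\]
Rule \eqref{move} gives $B(e^j\wedge\bar e^j\wedge\gamma,\gamma)=|e^j\wedge\gamma|^2$. Applied twice, it gives $B(\bar\eta\wedge\alpha,\beta)=-B(\alpha,\eta\wedge\beta)$ for every $2$-form $\eta$. Thus $B(\eta_a\wedge\bar\eta_a\wedge\gamma,\gamma)=-|\eta_a\wedge\gamma|^2$, and \eqref{identity} follows.

Finally, \eqref{inequality} holds because $\sum_j|e^j\wedge\gamma|^2=\sum_p(n-p)|\gamma_p|^2$.
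\end{proof}

\section{Proof of the numerical criterion}

In this section we assume Theorem~\ref{Main2}.

\begin{prop}\label{Induction}
Suppose that $\chi$ is plurinegative and $L$ is nef, and let $0\le m\le n$. Assume that $\int_V\omega_0^{\dim V}\ne0$ for every irreducible subvariety $V\subseteq M$ with $0<\dim V\le m$. Then $L$ is ample on every analytic subset of dimension at most $m$.
\end{prop}

\begin{proof}
We use induction on $m$. The case $m=0$ is trivial. Let $V$ be irreducible of dimension $m\ge1$, and take $\mu:Y\to V$, $\chi_Y$ and $\rho$ from Lemma~\ref{Resolve}. The bundle $\mu^*L$ is nef, so $[\mu^*\omega_0]$ contains a closed positive current $T$.

Fix $c>0$. By Theorem~\ref{SiuSkoda} and the proper mapping theorem, $Z=\mu(E_c(T))$ is an analytic subset of $M$ of dimension less than $m$. By induction, $L$ is ample on $Z$. Lemma~\ref{Extend} gives $v\in C^\infty(M)$ and $\delta>0$ with $\omega_0+\ddb v\ge\delta\chi$ near $Z$. The quasi-psh function $u=\mu^*v+\delta\rho$ then satisfies
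\[
 \mu^*\omega_0+\ddb u\ge\delta(\mu^*\chi+\ddb\rho)\ge\delta\chi_Y
\]
near $E_c(T)$. Hence Theorem~\ref{Main2} applies on $Y$, and
\[
 (2\pi)^m\vol(\mu^*L)=\int_V\omega_0^m\ne0.
\]
This number is therefore positive, and $V$ is Moishezon by Theorem~\ref{Moi}(1).

It follows that every analytic subset of dimension at most $m$ is Moishezon, and that $L$ has positive top self-intersection on each of its irreducible subvarieties of positive dimension. Theorem~\ref{Moi}(3) completes the induction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Main1}]
Kodaira's embedding theorem gives $(1)\Rightarrow(2)$, the Calabi--Yau theorem gives $(2)\Rightarrow(1)$, and $(2)\Rightarrow(3)$ is clear. For $(3)\Rightarrow(2)$, note that $\int_M\omega_0^n=\int_Mc_0\chi^n>0$, and apply Proposition~\ref{Induction} with $m=n$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Cor}]
By Proposition~\ref{Induction} with $m=n-1$ and Lemma~\ref{Extend}, $L$ is big near every proper analytic subset. So Theorem~\ref{Main2} applies to any closed positive current in $[\omega_0]$.
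\end{proof}

\section{Proof of the volume formula}

We now derive Theorem~\ref{Main2} from Theorem~\ref{Main3}.

\begin{lem}\label{Siegel}
Let $E$ be a holomorphic vector bundle on $M$. If
\[
 \limsup_{k\to\infty}k^{-n}h^0(M,E\otimes L^k)>0,
\]
then $M$ is Moishezon.
\end{lem}

\begin{proof}
We claim that for every torsion-free coherent sheaf $\mathcal E$ there are finitely many line bundles $A_i$ such that
\[
 h^0(\mathcal E\otimes L^k)\le\sum_ih^0(A_i\otimes L^k)\qquad\text{for all }k.
\]
If no twist $\mathcal E\otimes L^k$ has a nonzero section, there is nothing to prove. Otherwise a section gives an injection $L^{-k}\to\mathcal E$. Let $\mathcal A$ be the saturation of its image. Then $\mathcal A$ embeds in the line bundle $\mathcal A^{**}$, and $\mathcal E/\mathcal A$ is torsion-free of smaller rank. The claim follows by induction on the rank.

Hence there are a line bundle $A$ and a constant $c>0$ with $h^0(A\otimes L^k)\ge ck^n$ for infinitely many $k$. Replacing $A$ by some $A\otimes L^{k_0}$, we may assume that $A$ has a nonzero section. Then $h^0(A^j\otimes L^k)\ge h^0(A\otimes L^k)$ for all $j\ge1$. Let $P$ be the $\mathbb P^1$-bundle of one-dimensional quotients of $L\oplus(A\otimes L)$. For infinitely many $k$,
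\[
 h^0(P,\mathcal O_P(k))=\sum_{j=0}^kh^0(M,A^j\otimes L^k)\ge ck^{n+1}.
\]
Since $\dim P=n+1$, both $P$ and $M$ are Moishezon by Theorem~\ref{Moi}(1).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Main2}]
If $M$ is Moishezon, the result is Theorem~\ref{Moi}(2). Suppose that it is not. Then $\vol(L)=0$, and Lemma~\ref{Siegel} gives $h^0(\Omega^p\otimes L^k)=o(k^n)$ for each $p$. The bundle $L^k$, with the current $kT$, satisfies the hypotheses of Theorem~\ref{Main3}. Hence $\ind(L^k)=o(k^n)$. On the other hand, the Hirzebruch--Riemann--Roch theorem gives
\[
 \ind(L^k)=\frac{c_1(L)^n}{n!}k^n+O(k^{n-1}).
\]
Thus $c_1(L)^n=0=\vol(L)$.
\end{proof}

\section{The family of metrics}

From now on we assume the hypotheses of Theorem~\ref{Main3}. Write $T=\omega_0+\ddb\varphi$ with $\varphi\le-1$, and put $Z=E_{1/2}(T)$. By Theorem~\ref{SiuSkoda}, $e^{-2\varphi}$ is locally integrable on $M\setminus Z$.

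We need metrics that are strictly positive near $Z$ at the scale of a small parameter $s$, up to an error that disappears as a second parameter $j$ tends to infinity.

\begin{prop}\label{Weights}
There are constants $\delta,A,C_0,s_0>0$, a compact set $F\subset M\setminus Z$, a function $G\in L^1_{\mathrm{loc}}(M\setminus Z)$, and uniformly bounded continuous functions $\lambda_j\ge0$ with the following property. For $0<s\le s_0$ and $j\ge1$, there is $\psi=\psi_{s,j}\in C^\infty(M)$ such that
\begin{equation}\label{uniform}
 \psi\le0,\qquad \ddb\psi\ge-C_0\chi,\qquad e^{-\psi}\le G,
\end{equation}
and
\begin{equation}\label{curvature}
 \omega_0+\ddb\psi\ge s(\delta-A\mathbf 1_F-\lambda_j)\chi.
\end{equation}
Moreover, for each fixed $s$,
\begin{equation}\label{small}
 \lim_{j\to\infty}\int_M\lambda_je^{-\psi_{s,j}}=0.
\end{equation}
\end{prop}

\begin{proof}
Since $L$ is big near $Z$, there are a quasi-psh function $u\le-1$, an open set $U\supset Z$ and a constant $\delta>0$ with $\omega_0+\ddb u\ge2\delta\chi$ on $U$. If $Z$ is empty, take $U=\emptyset$ and $u=-1$. Choose $A>0$ with $\omega_0+\ddb u\ge(2\delta-A)\chi$ on $M$. Choose a continuous function $\zeta:M\to[0,1]$ that equals $1$ near $M\setminus U$ and has compact support $F\subset M\setminus Z$. Then
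\[
 \omega_0+\ddb u\ge(2\delta-A\zeta)\chi\quad\text{on }M.
\]
Apply Theorem~\ref{Reg} and discard finitely many terms. We obtain smooth functions $u_j$ with $u\le u_j\le0$ and
\[
 \omega_0+\ddb u_j\ge(2\delta-A\zeta-\lambda_j)\chi.
\]
Here $0\le\lambda_j\le\lambda_1$, and $\lambda_j\to0$ almost everywhere. By Theorem~\ref{SiuSkoda}, there is $0<s_0\le\min(\delta,1)$ such that $e^{-2s_0u}\in L^1(M)$.

Fix $0<s\le s_0$. Since $L$ is nef, there is a smooth function $w\le-1$ with $\omega_0+\ddb w\ge-\frac12s^2\chi$. The bounded function $\max(\varphi,w)$ satisfies the same inequality. Applying Theorem~\ref{Reg} to it, we obtain a smooth function $\varphi_s$ with
\[
 \varphi\le\varphi_s\le0,\qquad \omega_0+\ddb\varphi_s\ge-s^2\chi.
\]
Define
\[
 \psi_{s,j}=(1-s)\varphi_s+su_j.
\]
Then \eqref{curvature} holds because $s\le\delta$. It implies the middle inequality of \eqref{uniform}, with $C_0$ independent of $s$ and $j$. We also have $\varphi+s_0u\le\psi_{s,j}\le0$. So we may take $G=e^{-\varphi-s_0u}$, which is locally integrable on $M\setminus Z$ by the Cauchy--Schwarz inequality.

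For fixed $s$, the function $\varphi_s$ is bounded, so $e^{-\psi_{s,j}}\le C_se^{-s_0u}\in L^1(M)$. Dominated convergence gives \eqref{small}.
\end{proof}

\section{Weighted estimates}

Pointwise norms are now taken with respect to $\chi$ and the fixed metric $h_0$. We write $\|f\|_\psi^2=\int_M|f|^2e^{-\psi}$. Note that $\int_M|f|^2\le\|f\|_\psi^2$ when $\psi\le0$.

\begin{lem}\label{Local}
Let $E$ be a Hermitian holomorphic vector bundle on $M$. Let $K\subset W\subset M$ with $K$ compact and $W$ open, and let $C_0,\epsilon>0$. There is a constant $C$ such that
\[
 \int_Kg|f|^2e^{-\psi}\le\epsilon\int_W|\db f|^2e^{-\psi}+C\Big(\int_Kge^{-\psi}\Big)\Big(\int_M|f|^2+\int_W|\db f|^2e^{-\psi}\Big)
\]
for all smooth sections $f$ of $E$, all measurable $g:M\to[0,1]$, and all smooth $\psi\le0$ with $\ddb\psi\ge-C_0\chi$.
\end{lem}

\begin{proof}
Fix a finite atlas of relatively compact charts that trivialize $E$. For small $r$, cover $K$ by finitely many coordinate balls $B_a$ of radius $r$. We can arrange that the doubled balls $2B_a$ lie in $W$ and have overlap bounded independently of $r$.

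In each chart, $\psi$ plus a fixed multiple of $|z|^2$ is plurisubharmonic. Applying Theorem~\ref{Hor} to each component of $f$, we get a section $v_a$ on $2B_a$ with $\db v_a=\db f$ and
\[
 \int_{2B_a}|v_a|^2e^{-\psi}\le C'r^2\int_{2B_a}|\db f|^2e^{-\psi},
\]
where $C'$ is independent of $r$ and $\psi$. The section $f-v_a$ is holomorphic. Since $\psi\le0$, the mean value inequality gives
\[
 \sup_{B_a}|f-v_a|^2\le C''r^{-2n}\int_{2B_a}\big(|f|^2+|v_a|^2e^{-\psi}\big).
\]
On $K\cap B_a$ we have $g|f|^2\le2|v_a|^2+2g|f-v_a|^2$. Multiply by $e^{-\psi}$, integrate, and sum over $a$. The terms containing $|v_a|^2$ contribute at most a fixed multiple of $r^2\int_W|\db f|^2e^{-\psi}$. It remains to fix $r$ so small that this multiple of $r^2$ is at most $\epsilon$.
\end{proof}

Call a smooth section $\gamma$ of $S$ \emph{reduced} if each $\gamma_p$ is orthogonal to $H^0(M,\Omega^p\otimes L)$ in the unweighted $L^2$ product. This notion does not depend on $\psi$.

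\begin{lem}\label{Gap}
For every compact set $K\subset M\setminus Z$ there is a constant $C_K$ such that
\[
 \int_M|\gamma|^2+\int_K|\gamma|^2e^{-\psi}\le C_K\|\nb\gamma\|_\psi^2
\]
for all reduced $\gamma$ and all smooth $\psi$ satisfying \eqref{uniform}.
\end{lem}

\begin{proof}
We prove the estimate with $\gamma_p$ in place of $\gamma$ on the left, for all $K$ at once, by induction on $p$. It is trivial for $p<0$. Put $N=\|\nb\gamma\|_\psi$.

The elliptic operator $\db^*\db$ on sections of $\Omega^p\otimes L$, formed with the fixed metrics, has a positive lower bound on the orthogonal complement of its kernel. By \eqref{triangular} and the induction hypothesis,
\[
 \int_M|\gamma_p|^2\le C\int_M|\db\gamma_p|^2\le C\Big(N^2+\int_M|\gamma_{p-2}|^2\Big)\le CN^2.
\]
Choose an open set $W$ with $K\subset W\subset\overline W\subset M\setminus Z$. The induction hypothesis for the compact set $\overline W$ gives
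\[
 \int_W|\db\gamma_p|^2e^{-\psi}\le2N^2+C\int_{\overline W}|\gamma_{p-2}|^2e^{-\psi}\le CN^2.
\]
Finally, $\int_Ke^{-\psi}\le\int_KG<\infty$. Lemma~\ref{Local}, with $g=1$ and $\epsilon=1$, yields $\int_K|\gamma_p|^2e^{-\psi}\le CN^2$.
\end{proof}

The curvature term in \eqref{inequality} does not involve $\gamma_n$. We therefore set
\[
 \gamma'=\sum_{p<n}\gamma_p.
\]

\begin{lem}\label{Error}
Fix $0<s\le s_0$. For all sufficiently large $j$, the weight $\psi=\psi_{s,j}$ satisfies
\[
 n\int_M\lambda_j|\gamma'|^2e^{-\psi}\le\delta\big(\|\nb\gamma\|_\psi^2+\|\gamma'\|_\psi^2\big)
\]
for every smooth section $\gamma$ of $S$.
\end{lem}

\begin{proof}
Let $\Lambda>0$ be an upper bound for all $\lambda_j$, and put $I_j=\int_M\lambda_je^{-\psi_{s,j}}$. Apply Lemma~\ref{Local} to $f=\gamma'$, with $K=W=M$ and $g=\lambda_j/\Lambda$. For every $\epsilon>0$ this gives
\[
 \int_M\lambda_j|\gamma'|^2e^{-\psi}\le(\Lambda\epsilon+C_\epsilon I_j)\big(\|\db\gamma'\|_\psi^2+\|\gamma'\|_\psi^2\big),
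\]
where $C_\epsilon$ is independent of $j$. By \eqref{triangular},
\[
 \|\db\gamma'\|_\psi^2\le C\big(\|\nb\gamma\|_\psi^2+\|\gamma'\|_\psi^2\big),
\]
where $C$ depends only on $\chi$. First choose $\epsilon$ small, and then use \eqref{small} to choose $j$ large.
\end{proof}

\section{Proof of the index inequality}

\begin{proof}[Proof of Theorem~\ref{Main3}]
Take the data of Proposition~\ref{Weights}, and let $C_F$ be the constant of Lemma~\ref{Gap} for the compact set $F$. It is independent of $s$ and $j$. Fix $0<s\le s_0$ with
\begin{equation}\label{choice}
 s(nAC_F+\delta)<1.
\end{equation}
Then fix $j$ so large that Lemma~\ref{Error} applies. Put $\psi=\psi_{s,j}$, and let $\cD$ be the operator of Section~3 for the smooth metric $h=h_0e^{-\psi}$. The curvature form of $h$ is $\omega_0+\ddb\psi$.

We claim that every reduced $\gamma\in\ker\cD$ is zero. Put $N=\|\nb\gamma\|_\psi$. Apply \eqref{inequality} with $m$ equal to the smallest eigenvalue of the curvature form. By \eqref{curvature}, and since $1\le n-p\le n$ for $p<n$,
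\[
 N^2+s\delta\|\gamma'\|_\psi^2\le snA\int_F|\gamma'|^2e^{-\psi}+sn\int_M\lambda_j|\gamma'|^2e^{-\psi}.
\]
By Lemmas~\ref{Gap} and~\ref{Error}, the right side is at most
\[
 snAC_FN^2+s\delta N^2+s\delta\|\gamma'\|_\psi^2.
\]
Thus $N^2\le s(nAC_F+\delta)N^2$, and \eqref{choice} forces $N=0$. Lemma~\ref{Gap} now gives $\gamma=0$, which proves the claim.

Consequently, the unweighted orthogonal projections
\[
 \ker\cD^+\longrightarrow\bigoplus_{q\ \mathrm{even}}H^0(M,\Omega^{n-q}\otimes L),\qquad
 \ker\cD^-\longrightarrow\bigoplus_{q\ \mathrm{odd}}H^0(M,\Omega^{n-q}\otimes L)
\]
are injective. By Lemma~\ref{Index}, their sources have dimension at least $\ind(L)$ and $-\ind(L)$, respectively. This proves both inequalities.
\end{proof}

\end{document}
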